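# The sharp constant in Kato's theorem on positive eigenvalues, in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kato proved in 1959 that $-\Delta+V$ on $\mathbb R^d$ has no eigenvalue above $a^2$, where $a=\limsup|x||V(x)|$. We show that for real $V$ the optimal bound is $4a^2/\pi^2$ in every dimension. This was known only for one-dimensional or radial potentials. More generally, we find the exact threshold in the Kato–Agmon–Simon theorem and the exact minimal growth rate of solutions above it. The main tool is a sharp $L^1$ Bernstein inequality for nonnegative trigonometric polynomials, which replaces averaging over the Prüfer angle.

## 1. Introduction

Write $r=|x|$ and $\Omega_R=\{x\in\mathbb R^d:r>R\}$. Let $a,b\ge0$. We consider potentials $V=V_1+V_2$, with $V_1,V_2$ real and bounded, such that

$$
\limsup_{r\to\infty} r|V_1|\le a,\qquad \lim_{r\to\infty}V_2=0,\qquad \limsup_{r\to\infty}\,x\cdot\nabla V_2\le b. \tag{1}
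$$

The last condition means that for each $\varepsilon>0$, $x\cdot\nabla V_2\le b+\varepsilon$ as distributions on some $\Omega_R$. Such potentials can have positive eigenvalues, as von Neumann and Wigner discovered. We determine how large these eigenvalues can be.

### Previous results

For $V_2=0$, Kato [10] excluded eigenvalues $E>a^2$. For $a=0$, Simon [13] excluded $E>b$ and Agmon [1] excluded $E>b/2$. To my knowledge, the best bound available for $d\ge2$ is

$$
E\le\left(\frac a2+\sqrt{\frac{a^2}4+\frac b2}\right)^2. \tag{2}
$$

See Avramska-Lukarska, Hundertmark and Kovařík [4], who also allow singular potentials and magnetic fields, which we do not treat. For $b=0$, (2) is still Kato's bound.

More is known for $d=1$, and hence for radial potentials. For $V_2=0$, Atkinson and Everitt [3] proved the optimal bound $E\le4a^2/\pi^2$, which was also found by Halvorsen (see [7] and [14, §12]). Liu [11] showed that the endpoint is attained, and found the corresponding constant for one-dimensional Stark type operators. The one-dimensional discrete problem was recently completed in [5]. For radial examples in $\mathbb R^d$, see also [2].

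Thus for $d\ge2$ the best constant in Kato's theorem was known only to lie in $[4/\pi^2,1]$.

### New results

Define

$$
\Lambda(a,b)=\left(\frac a\pi+\sqrt{\frac{a^2}{\pi^2}+\frac b2}\right)^2,\qquad
\sigma(E)=1-\frac{2a}{\pi\sqrt E}-\frac b{2E}.
$$

For $E>0$, we have $\sigma(E)>0$ exactly when $E>\Lambda(a,b)$.

**Theorem 1.** Let $d\ge1$.

(a) If $V$ satisfies (1), then $-\Delta+V$ on $L^2(\mathbb R^d)$ has no eigenvalue $E>\Lambda(a,b)$. In particular, if $\limsup r|V|\le a$, there is no eigenvalue above $4a^2/\pi^2$.

(b) Every $E\in(0,\Lambda(a,b)]$ is an eigenvalue of $-\Delta+V$ for some smooth radial $V$ satisfying (1).

Part (a) assumes no symmetry and no regularity of $V_1$. It strictly improves (2) whenever $a>0$. Part (b) shows that it is optimal for every $(d,a,b)$.

For a function $u$ defined near infinity, put

$$
N(\rho)=\int_{\rho<r<2\rho}|u|^2\,dx .
$$

**Theorem 2.** Let $V$ satisfy (1) on $\Omega_{R_0}$, and let $E>\Lambda(a,b)$. Suppose $u\in H^2_{\rm loc}(\Omega_{R_0})$ solves $-\Delta u+Vu=Eu$ and does not vanish identically near infinity. Then

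$$
\rho^{-s}N(\rho)\to\infty\quad\text{as }\rho\to\infty,\qquad\text{for every }s<\sigma(E).
$$

The conclusion can fail for $s=\sigma(E)$.

The same proof extends Liu's one-dimensional theorem [11, Theorem 1.1] to all dimensions.

**Theorem 3.** Let $0<\alpha<2$, and let $q\in L^\infty_{\rm loc}(\mathbb R^d)$ be real with

$$
\limsup_{r\to\infty} r^{1-\alpha/2}|q|<\frac{(2-\alpha)\pi}4 .
$$

Then $-\Delta u-r^\alpha u+qu=Eu$ has no nonzero $L^2$ solution for any $E\in\mathbb R$. The constant cannot be increased.

### Method

The idea we take from [11], which goes back to [3], is the following. In Prüfer variables, a potential changes the logarithm of the amplitude at a rate proportional to $V\sin2\theta$. The extremal potential is therefore $-(a/r)\operatorname{sgn}\sin2\theta$, and the sharp constant comes from the mean value $2/\pi$ of $|\sin2\theta|$. Liu reaches the endpoint by gluing such potentials with coupling constants that decrease to the critical one.

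For $d\ge2$ there is no usable Prüfer equation along a ray, because the angular Laplacian need not be small. Nor can one succeed by treating $V(r\,\cdot)$ merely as a self-adjoint operator of norm $a/r$. Indeed, for $\nu>1/2$ the function $y=r^{-\nu}e^{ikr}$ is square integrable at infinity, and $|y''+k^2y|\sim(2k\nu/r)|y|$. Viewed as $\mathbb R^2$-valued, it solves a Schrödinger equation with a real symmetric matrix potential (a multiple of a reflection) of norm $\sim 2k\nu/r$. So Kato's constant is optimal for systems.

We therefore restate the averaging without the angle. For $f=\sin(x+\theta_0)$, it says that the mean of $|(f^2)'|$ is $4/\pi$ times the mean of $f^2$. This persists, as an inequality, for all functions with frequencies in $[-1,1]$.

**Theorem 4.** If $T\ge0$ is a trigonometric polynomial of degree at most $n$, then

$$
\int_0^{2\pi}|T'|\le\frac{2n}\pi\int_0^{2\pi}T. \tag{3}
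$$

If $0\le G\in L^1(\mathbb R)$ and $\operatorname{supp}\widehat G\subset[-\tau,\tau]$, then

$$
\int_{\mathbb R}|G'|\le\frac{2\tau}\pi\int_{\mathbb R}G. \tag{4}
$$

Here $\widehat G(\xi)=\int G(x)e^{-ix\xi}dx$. Equality holds in (3) for $T=1+\cos nt$. Without positivity, the best constant in $\|T'\|_1\le C\|T\|_1$ is the classical $C=n$. I do not know of an earlier occurrence of (3).

Section 2 proves Theorem 4, and Section 3 transfers it to $\mathbb R^d$. Section 4 inserts it into a weighted virial argument, whose general scheme is classical [1, 8, 10], [9, §14.7]. Section 5 constructs the examples by Liu's gluing method.

Unmarked norms are $L^2$ norms.

## 2. The Bernstein inequality

Let $K(x)=\cos x$ for $|x|<\pi/2$, and $K(x)=0$ otherwise. Then $\|K\|^2=\pi/2$, and

$$
\widehat K(\xi)=\int_{-\pi/2}^{\pi/2}\cos x\cos\xi x\,dx\ge\frac\pi2\qquad\text{for }|\xi|\le1. \tag{5}
$$

The next lemma resembles the large sieve, and writing $f$ as a convolution follows [6]. However, the points need not be separated. Alternation of signs is used instead.

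**Lemma 5.** Let $g\in L^2_{\rm loc}(\mathbb R)$ be real, and let $f=K*g$. Suppose $x_1<\dots<x_m$ and $(-1)^jf(x_j)\ge0$ for all $j$. Then

$$
\sum_{j=1}^m f(x_j)^2\le\frac\pi2\int_I g^2,\qquad I=[x_1-\tfrac\pi2,\;x_m+\tfrac\pi2].
$$

*Proof.* Put $K_j=K(\cdot-x_j)$. For $i<j$ and $s\le t$,

$$
K_i(s)K_j(t)\ge K_i(t)K_j(s). \tag{6}
$$

This standard inequality holds because $K$ is log-concave: the two arguments of $K$ on the left lie between those on the right and have the same sum.

Define

$$
y_j=|f(x_j)|,\qquad M=\max_j y_jK_j,\qquad c_j=\inf_{t:\,K_j(t)>0}\frac{M(t)}{K_j(t)} .
$$

(This is a multiplicative form of the double $c$-transform of optimal transport.) Then $y_j\le c_j<\infty$, and $c_jK_j\le M$ everywhere.

We claim that for every $x$ and all $i<j<l$,

$$
c_jK_j(x)\ge\min\{c_iK_i(x),\,c_lK_l(x)\}. \tag{7}
$$

Take $t$ with $K_j(t)>0$. By (6),

$$
\begin{aligned}
M(t)K_j(x)&\ge c_iK_i(t)K_j(x)\ge c_iK_i(x)K_j(t)&&\text{if }t\le x,\\
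M(t)K_j(x)&\ge c_lK_l(t)K_j(x)\ge c_lK_l(x)K_j(t)&&\text{if }t\ge x.
\end{aligned}
$$

Dividing by $K_j(t)$ and taking the infimum over $t$ gives (7).

By (7), each set $\{j:c_jK_j(x)>\lambda\}$ consists of consecutive integers. The sum of $(-1)^j$ over it is thus $0$ or $\pm1$, and the set is empty for $\lambda\ge M(x)$. Integrating over $\lambda>0$ gives

$$
\Big|\sum_j(-1)^jc_jK_j(x)\Big|\le M(x).
$$

Since $K$ is even, $y_j=(-1)^j\int gK_j$. Hence

$$
\sum_j y_j^2\le\sum_j c_jy_j=\int g\sum_j(-1)^jc_jK_j\le\|g\|_{L^2(I)}\|M\|.
$$

Finally, $M^2\le\sum y_j^2K_j^2$, so $\|M\|^2\le\frac\pi2\sum y_j^2$. The lemma follows. ∎

**Proof of Theorem 4.** We may assume $n\ge1$.

*Step 1: reduction to real zeros.* The nonnegative trigonometric polynomials of degree at most $n$ with integral $1$ form a compact convex set in a finite-dimensional space. The convex functional $\int|T'|$ attains its maximum on this set at an extreme point $T$.

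List the real zeros of $T$ modulo $2\pi$ as $t_1,\dots,t_m$, each repeated according to half its multiplicity. Then $m\le n$. Put

$$
S(t)=\prod_{j=1}^m\sin^2\frac{t-t_j}2 .
$$

Since $S$ and $T$ have the same real zeros with the same multiplicities, $S\le CT$ for some $C$.

Suppose $m<n$. Choose $c$ so that $U=(\cos t-c)S$ has integral zero. Then $U\neq0$, and $T\pm\varepsilon U$ both belong to the convex set for small $\varepsilon$. This contradicts extremality. Hence $m=n$, and $T$ is a multiple of $S$.

It therefore suffices to prove (3) for

$$
T=F^2,\qquad F(t)=\prod_{j=1}^n\sin\frac{t-t_j}2 .
$$

By continuity, we may assume that the $t_j$ are distinct modulo $2\pi$.

*Step 2: proof of (3).* The derivative $T'$ has at most $2n$ zeros per period. It vanishes at the $n$ zeros of $T$ and at least once between consecutive ones, so it vanishes exactly once between them. Enumerate these local maxima of $T$ in increasing order as $s_j$, $j\in\mathbb Z$. The signs of $F(s_j)$ alternate, so we can arrange that $(-1)^jF(s_j)>0$. We have $s_{j+n}=s_j+2\pi$ and

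$$
\int_0^{2\pi}|T'|=2\sum_{j=1}^nF(s_j)^2=\sum_{j=1}^{2n}F(s_j)^2 .
$$

The function $f(x)=F(2x/n)$ has period $\ell=2\pi n$, and its frequencies lie in $[-1,1]$. Divide its Fourier coefficients by $\widehat K$. By (5), this gives a real $\ell$-periodic $g$ with

$$
f=K*g,\qquad \int_0^\ell g^2\le\frac4{\pi^2}\int_0^\ell f^2 .
$$

Apply Lemma 5 to the points $x_j=ns_j/2$, $1\le j\le2np$. The interval $I$ has length at most $(p+1)\ell$. Dividing by $p$ and letting $p\to\infty$, we get

$$
\sum_{j=1}^{2n}F(s_j)^2\le\frac\pi2\int_0^\ell g^2\le\frac2\pi\int_0^\ell f^2=\frac{2n}\pi\int_0^{2\pi}T .
$$

*Step 3: proof of (4).* We have $G=G*\psi$ for a Schwartz function $\psi$, so $G'\in L^1$. Now let $\ell=2\pi n/\tau$. The periodization $G_\ell=\sum_{j\in\mathbb Z}G(\cdot+j\ell)$ is a nonnegative trigonometric polynomial of degree at most $n$ in the variable $2\pi x/\ell$. By (3),

$$
\int_{|x|<\ell/2}|G'|-\int_{|x|>\ell/2}|G'|\le\int_{-\ell/2}^{\ell/2}|G_\ell'|\le\frac{2\tau}\pi\int_{\mathbb R}G .
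$$

Let $n\to\infty$. ∎

## 3. Averaging in $\mathbb R^d$

To treat Theorems 1–3 together, in this section and the next we fix

$$
k=k(r)=\kappa r^{\alpha/2},\qquad\kappa>0,\quad0\le\alpha<2 .
$$

For Theorems 1 and 2, $k$ is the constant $\sqrt E$. Note that $rk(r)\to\infty$ as $r\to\infty$.

Let $\mathcal D_R$ be the space of real $H^2$ functions with compact support in $\Omega_R$. For $v\in\mathcal D_R$ put

$$
Y=\|kv\|,\qquad W=\|k^{-1}(\Delta+k^2)v\|,\qquad J=\int k\,|\partial_r(v^2)|\,dx .
$$

Integration by parts gives $\|\nabla v\|^2\le Y^2+YW$, so

$$
\|\nabla v\|\le Y+W. \tag{8}
$$

Cauchy–Schwarz gives $J\le2Y(Y+W)$, which would lead to the old bound (2). We replace the constant $2$ by $4/\pi$.

**Proposition 6.** For every $\varepsilon>0$ there are $R$ and $C_\varepsilon$ such that

$$
J\le\Big(\frac4\pi+\varepsilon\Big)Y^2+C_\varepsilon W^2\qquad\text{for all }v\in\mathcal D_R .
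$$

*Proof. Step 1: constant direction and frequency.* Let $0<\delta<1$ and $\lambda>0$, and let $e$ be a unit vector. We claim that every real $h\in H^2(\mathbb R^d)$ satisfies

$$
\lambda\int|\partial_e(h^2)|\le\Big(\frac4\pi+3\delta\Big)\lambda^2\|h\|^2+C_\delta\lambda^{-2}\|(\Delta+\lambda^2)h\|^2. \tag{9}
$$

By scaling, take $\lambda=1$. Write $h=h_0+h_1$, where $\widehat{h_0}=\widehat h\,\mathbf 1_{|\xi|\le1+\delta}$. Both parts are real.

On almost every line parallel to $e$, the function $h_0$ is square integrable with frequencies in $[-1-\delta,1+\delta]$. Apply (4) to its square, with $\tau=2(1+\delta)$, and integrate over the lines. This gives

$$
\int|\partial_e(h_0^2)|\le\frac4\pi(1+\delta)\|h\|^2 .
$$

By Plancherel, $\|h_0\|_{H^1}\le3\|h\|$ and $\|h_1\|_{H^1}\le C_\delta\|(\Delta+1)h\|$. Therefore

$$
\int|\partial_e(2h_0h_1+h_1^2)|\le\delta\|h\|^2+C_\delta\|(\Delta+1)h\|^2 .
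$$

Adding the two estimates proves (9).

*Step 2: localization.* Let $0<\eta<1/2$. Choose a smooth, locally finite partition $\sum_j\chi_j^2=1$ on $\mathbb R^d\setminus\{0\}$, numbers $k_j>0$ and unit vectors $e_j$ such that

$$
|k_j/k-1|\le\eta\quad\text{and}\quad|e_j-x/r|\le\eta\quad\text{on }\operatorname{supp}\chi_j,
$$

$$
\sum_j|\nabla\chi_j|^2\le C_\eta r^{-2},\qquad\sum_j|\Delta\chi_j|^2\le C_\eta r^{-4}.
$$

For example, multiply a fine partition by translates in the variable $\log r$ with a fine finite partition on the sphere.

Put $v_j=\chi_jv$. By (8) and $rk\to\infty$, if $R$ is large in terms of $\eta$, then

$$
\sum_j\|\nabla v_j\|^2\le2(Y+W)^2,\qquad\sum_j\|k^{-1}[\Delta,\chi_j]v\|^2\le\eta^2(Y+W)^2 .
$$

We have

$$
(\Delta+k_j^2)v_j=\chi_j(\Delta+k^2)v+[\Delta,\chi_j]v+(k_j^2-k^2)v_j .
$$

Hence, with $C$ denoting absolute constants,

$$
\sum_jk_j^{-2}\|(\Delta+k_j^2)v_j\|^2\le C(W^2+\eta^2Y^2).
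$$

Also $v^2=\sum v_j^2$, and $|kx/r-k_je_j|\le2\eta k$ on $\operatorname{supp}\chi_j$. Applying (9) to each $v_j$, we obtain

$$
\begin{aligned}
J&\le\sum_jk_j\int|\partial_{e_j}(v_j^2)|+4\eta\sum_j\|kv_j\|\,\|\nabla v_j\|\\
&\le\Big(\frac4\pi+3\delta\Big)(1+\eta)^2Y^2+CC_\delta(W^2+\eta^2Y^2)+C\eta(Y^2+W^2).
\end{aligned}
$$

Choose first $\delta$, then $\eta$, and then $R$. ∎

## 4. Lower bounds for solutions

Let $V=V_1+V_2$, with $V_1,V_2$ real and locally bounded on $\Omega_{R_0}$. Assume that for some $A,B\ge0$, as $r\to\infty$,

$$
r|V_1|\le(A+o(1))k,\qquad V_2=o(k^2),\qquad x\cdot\nabla V_2\le(B+o(1))k^2. \tag{10}
$$

The last inequality is meant in the sense of distributions. Put

$$
L=-\Delta+V-k^2,\qquad\sigma=1-\frac\alpha2-\frac{2A}\pi-\frac B2 .
$$

We assume $\sigma>0$ throughout this section.

**Theorem 7.** Let $u\in H^2_{\rm loc}(\Omega_{R_0})$ solve $Lu=0$. If $\liminf_{\rho\to\infty}\rho^{-s}N(\rho)=0$ for some $s\in[0,\sigma)$, then $u$ vanishes near infinity.

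The proof uses the estimate

$$
\|kw\phi\|\le C\|rwL\phi\|\qquad\text{for all }\phi\in\mathcal D_R, \tag{11}
$$

for two families of smooth radial weights $w>0$. Write $\mu=rw'/w$.

**Lemma 8.**

(i) Let $0\le s<\sigma$ and $M>0$. There are $R,C$ such that (11) holds for every weight with $\mu\ge-(s+\alpha)/2$ and $|\mu|+|r\mu'|\le M$.

(ii) There are $R,C,n_0$ such that (11) holds for $w=r^n$ and all $n\ge n_0$.

*Proof.* Put $v=w\phi$ and $D=x\cdot\nabla+\frac{d-2}2$. Define $Y,W,J$ for this $v$ as in Section 3, and put

$$
X=\|r^{-1}Dv\|,\qquad Z=\|rwL\phi\| .
$$

We must show that $Y\le CZ$. Direct computation gives

$$
wL\phi=Lv+\frac{2\mu}{r^2}Dv-\frac{\mu^2-r\mu'}{r^2}v, \tag{12}
$$

$$
2vDv=r\partial_r(v^2)+(d-2)v^2=\operatorname{div}(xv^2)-2v^2. \tag{13}
$$

Integration by parts gives

$$
\int\Delta v\,Dv=0,\qquad\int r^{-2}vDv=0,\qquad-2\int k^2vDv=(2+\alpha)Y^2. \tag{14}
$$

The first of these is the Rellich–Pohozaev identity, and the other two follow from (13).

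Below, $o(1)$ denotes a quantity that tends to zero as $R\to\infty$, uniformly in $\phi$. Use the first form of (13) for $V_1$ and the second for $V_2$. Since $V_1,V_2=o(k^2)$, (10) gives

$$
2\int VvDv\ge-(A+o(1))J-(B+o(1))Y^2 .
$$

Here the distributional inequality is tested against $v^2$. This is justified by mollification, because $v^2\in W^{1,1}$ is nonnegative and compactly supported.

Multiplying (12) by $2Dv$ and integrating, we find

$$
2ZX\ge(2+\alpha-B-o(1))Y^2-(A+o(1))J+4\int\mu\,\frac{(Dv)^2}{r^2}-2\int\frac{\mu^2-r\mu'}{r^2}\,vDv. \tag{15}
$$

The $o(1)$ terms in (15) do not depend on $w$.

(i) In this part, $o(1)$ may also depend on $M$. We may assume $Z\le Y$, since otherwise (11) holds with $C=1$.

By (12), together with $V=o(k^2)$ and $rk\to\infty$, we have $W\le o(1)(X+Y+Z)$. By (8), $X\le(1+o(1))Y+W$. Hence

$$
W\le o(1)Y,\qquad X\le(1+o(1))Y .
$$

Proposition 6 now gives $J\le(4/\pi+o(1))Y^2$.

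The third term on the right of (15) is at least $-2(s+\alpha)X^2$. The fourth is at most $C_M\|v/r\|X\le o(1)Y^2$ in absolute value. Thus

$$
2(1+o(1))ZY\ge\Big(2+\alpha-B-\frac{4A}\pi-2(s+\alpha)-o(1)\Big)Y^2=\big(2(\sigma-s)-o(1)\big)Y^2 .
$$

For large $R$, this gives $Y\le CZ$.

(ii) Now $\mu=n$, so the last term of (15) vanishes by (14). By (13), $J\le2XY+o(1)Y^2$. Since $\sigma>0$, the number $c=2+\alpha-B$ is positive. Thus, for a large $R$ independent of $n$,

$$
Z^2+X^2\ge\frac c2Y^2-2(A+1)XY+4nX^2\ge\frac c4Y^2+\Big(4n-\frac{4(A+1)^2}c\Big)X^2 .
$$

For large $n$, this gives $cY^2\le4Z^2$. ∎

**Proof of Theorem 7.** By taking real and imaginary parts, we may assume that $u$ is real.

Given $R$ from Lemma 8, fix a smooth radial $\psi$ with $\psi=0$ for $r\le R+1$ and $\psi=1$ for $r\ge R+2$. Fix a smooth $\zeta$ with $\zeta=1$ on $[0,4/3]$ and $\zeta=0$ on $[5/3,\infty)$. Since $|\Delta u|\le Cr^\alpha|u|$ for large $r$, Caccioppoli's inequality gives

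$$
\int_{4\rho/3<r<5\rho/3}|\nabla u|^2\le C\rho^\alpha N(\rho).
$$

Apply (11) to $\phi=\psi\,\zeta(r/\rho)\,u$, with $\rho$ large. On the annulus $4\rho/3\le r\le5\rho/3$ we have $|rL\phi|\le C(|\nabla u|+|u|/\rho)$. Elsewhere, $L\phi=-[\Delta,\psi]u$. Therefore

$$
\int_{r<\rho}(kw\psi u)^2\le C\|rw[\Delta,\psi]u\|^2+C\rho^\alpha N(\rho)\sup_{[\rho,2\rho]}w^2. \tag{16}
$$

*Step 1: rapid decay.* Fix $n\ge1$, put $\beta=(s+\alpha)/2$, and take

$$
w_t=r^n(1+tr)^{-n-\beta},\qquad t>0 .
$$

Then $-\beta\le\mu\le n$ and $|r\mu'|\le n+\beta$. So Lemma 8(i) applies, with $R$ and $C$ independent of $t$.

The last term of (16) is at most $C_t\,\rho^{-s}N(\rho)$, which tends to zero along a sequence $\rho\to\infty$. Since $w_t\le r^n$, we obtain

$$
\|kw_t\psi u\|\le C\|r^{n+1}[\Delta,\psi]u\|<\infty .
$$

Letting $t\downarrow0$ shows that $r^nu$ is square integrable near infinity. This holds for every $n$.

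*Step 2: vanishing.* Take $R$ from Lemma 8(ii), and $w=r^n$ with $n\ge n_0$. By Step 1, the last term of (16) tends to zero as $\rho\to\infty$. Since $[\Delta,\psi]u$ is supported in $r\le R+2$,

$$
\int_{r>R+2}\Big(\frac r{R+2}\Big)^{2n}k^2u^2\le C,
$$

with $C$ independent of $n$. Letting $n\to\infty$ gives $u=0$ on $\Omega_{R+2}$. ∎

**Proof of Theorems 1–3, apart from sharpness.** Take $\alpha=0$, $\kappa=\sqrt E$, $A=a/\sqrt E$ and $B=b/E$. Then $\sigma=\sigma(E)$.

If $u$ does not vanish near infinity, Theorem 7 gives $\liminf\rho^{-s'}N(\rho)>0$ for every $s'\in[0,\sigma)$. Choosing $s'>s$ proves the growth statement of Theorem 2.

An $L^2$ solution has $N(\rho)\to0$, so it vanishes near infinity by Theorem 7 with $s=0$. We now use the classical unique continuation theorem [12, §XIII.13]: an $H^2_{\rm loc}(\mathbb R^d)$ solution of $\Delta u=Qu$, with $Q$ locally bounded, that vanishes on a nonempty open set is zero. This proves Theorem 1(a).

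For Theorem 3, take $\kappa=1$, $V_1=q$, $V_2=-E$, $B=0$ and $A=\limsup r^{1-\alpha/2}|q|$. Then (10) holds because $\alpha>0$. The condition $\sigma>0$ is exactly $A<(2-\alpha)\pi/4$, and we conclude in the same way. ∎

## 5. Sharpness

**Proposition 9.** Let $d\ge1$, $a,b\ge0$ and $E>0$. There are smooth radial $V_1,V_2$ satisfying (1), and a smooth radial solution of $-\Delta u+(V_1+V_2)u=Eu$ on $\mathbb R^d$, such that for some $c>0$ and all large $\rho$,

$$
0<N(\rho)\le\rho^{\sigma(E)}e^{-c\sqrt{\log\rho}} .
$$

*Proof.* Put $k=\sqrt E$, $\sigma=\sigma(E)$ and $c_d=(d-1)(d-3)/4$. As in [11], we glue sign-type potentials whose couplings decrease to $a$. We add a sawtooth profile to produce $V_2$.

*Step 1: the profiles.* For $n\ge1$, define $\pi$-periodic functions by

$$
p_n^0(\theta)=-(a+n^{-1/2})\operatorname{sgn}\sin2\theta,\qquad q^0(\theta)=\frac bk\Big(\theta-\frac\pi2\Big)\quad(0<\theta<\pi).
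$$

The jumps of $q^0$ are downward, so $(q^0)'\le b/k$ as distributions. Write $\langle\cdot\rangle$ for the mean over $(0,\pi)$. Since $\langle|\sin2\theta|\rangle=2/\pi$ and $\langle(\theta-\pi/2)\sin2\theta\rangle=-1/2$,

$$
-\frac1k\big\langle(p_n^0+q^0)\sin2\theta\big\rangle=1-\sigma+\frac2{\pi k\sqrt n}.
$$

Mollify $p_n^0$ and $q^0$ with a nonnegative kernel at a sufficiently small scale, depending on $n$. This gives smooth, uniformly bounded, $\pi$-periodic functions $p_n,q_n$ with $|p_n|\le a+n^{-1/2}$ and $q_n'\le b/k$, such that

$$
\gamma_n:=-\frac1k\big\langle(p_n+q_n)\sin2\theta\big\rangle\ge1-\sigma+\frac1{\pi k\sqrt n}.
$$

*Step 2: gluing.* Let $\chi$ be smooth and nondecreasing, with $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$. The functions $\chi_n(r)=\chi(2^{-n}r)-\chi(2^{-n-1}r)$, $n\ge1$, are nonnegative and supported in $[2^n,2^{n+2}]$. Their sum is $1$ for $r\ge4$. Put

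$$
p(r,\theta)=\sum_n\chi_n(r)p_n(\theta),\qquad q(r,\theta)=\sum_n\chi_n(r)q_n(\theta),\qquad\gamma(r)=\sum_n\chi_n(r)\gamma_n .
$$

These functions are bounded, vanish for $r\le2$, and have $r$-derivatives $O(1/r)$. Moreover, for some $c_1>0$,

$$
\gamma(r)\ge1-\sigma+c_1(\log r)^{-1/2}\qquad(r\ge4). \tag{17}
$$

*Step 3: the potential.* Let $U(r,\theta)=(p+q)/r+c_d/r^2$. On $r\ge1$, solve the Prüfer system

$$
\theta'=k-\frac{U(r,\theta)}k\sin^2\theta,\qquad(\log\mathcal R^2)'=\frac{U(r,\theta)}k\sin2\theta. \tag{18}
$$

The right sides are smooth and bounded, so the solution is smooth and global. The function $y=\mathcal R\sin\theta$ satisfies $y'=k\mathcal R\cos\theta$ and $-y''+Uy=k^2y$.

Let $u_0$ be a nonzero, real, smooth radial solution of $-\Delta u_0=k^2u_0$ on $\mathbb R^d$. Choose the initial data in (18) so that $y$ and $r^{(d-1)/2}u_0$ have the same Cauchy data at $r=1$. These two functions then agree on $[1,2]$.

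Set $u=u_0$ for $r\le2$ and $u=r^{-(d-1)/2}y$ for $r\ge1$. Define

$$
V_1=\frac{p(r,\theta(r))}r,\qquad V_2=\frac{q(r,\theta(r))}r,
$$

extended by zero to $r\le1$. All these functions are smooth, and $-\Delta u+(V_1+V_2)u=Eu$.

Clearly $\limsup r|V_1|\le a$ and $V_2\to0$. Since $\theta'=k+O(1/r)$ is eventually positive and $\partial_\theta q\le b/k$,

$$
rV_2'=\theta'\,\partial_\theta q+\partial_rq-q/r\le b+O(1/r).
$$

So (1) holds.

*Step 4: the amplitude.* The function $h(r,\theta)=k^{-1}(p+q)\sin2\theta+\gamma(r)$ is $\pi$-periodic in $\theta$ with mean zero. Hence $H(r,\theta)=\int_0^\theta h(r,t)\,dt$ is bounded, and $\partial_rH=O(1/r)$. By (18),

$$
(\log\mathcal R^2)'=-\frac{\gamma(r)}r+\frac d{dr}\,\frac{H(r,\theta(r))}{kr}+O(r^{-2}).
$$

Integrating and using (17) gives

$$
\mathcal R(r)^2\le Cr^{\sigma-1}e^{-2c_1\sqrt{\log r}} .
$$

Finally, $N(\rho)=|\mathbb S^{d-1}|\int_\rho^{2\rho}y^2\,dr$, and $y$ does not vanish identically on any interval. The proposition follows. ∎

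**Proof of Theorem 1(b) and of sharpness in Theorem 2.** If $0<E\le\Lambda(a,b)$, then $\sigma(E)\le0$. Proposition 9 gives $\sum_{j\ge1}N(2^j)<\infty$, so $u\in L^2(\mathbb R^d)$ and $E$ is an eigenvalue. If $E>\Lambda(a,b)$, it gives a solution that does not vanish near infinity and has $\rho^{-\sigma(E)}N(\rho)\to0$. ∎

**Proof of sharpness in Theorem 3.** Let $E\in\mathbb R$ and $A>(2-\alpha)\pi/4$. By [11, Theorem 1.2], there is a real, locally bounded $q_1$ on $(0,\infty)$ with $\limsup r^{1-\alpha/2}|q_1|=A$, such that $-y''-r^\alpha y+q_1y=Ey$ has a nonzero real $L^2$ solution $y$.

After a change of sign, we can choose $r_0>0$ with $y(r_0)>0$. For $r\ge r_0$, put $u=r^{-(d-1)/2}y$ and $q=q_1-c_d/r^2$. Extend $u$ to a $W^{2,\infty}_{\rm loc}(\mathbb R^d)$ function that is positive on $r\le r_0$, and put $q=E+r^\alpha+\Delta u/u$ there. Then $u$ is a nonzero $L^2$ solution on $\mathbb R^d$, and $\limsup r^{1-\alpha/2}|q|=A$. ∎

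## References

1. S. Agmon, *Lower bounds for solutions of Schrödinger equations*, J. Analyse Math. 23 (1970), 1–25.
2. M. Arai and J. Uchiyama, *On the von Neumann and Wigner potentials*, J. Differential Equations 157 (1999), 348–372.
3. F. V. Atkinson and W. N. Everitt, *Bounds for the point spectrum for a Sturm–Liouville equation*, Proc. Roy. Soc. Edinburgh Sect. A 80 (1978), 57–66.
4. S. Avramska-Lukarska, D. Hundertmark and H. Kovařík, *Absence of positive eigenvalues of magnetic Schrödinger operators*, Calc. Var. Partial Differential Equations 62 (2023); arXiv:2003.07294.
5. J. Chu, W. Liu and K. Lyu, *Optimal bounds for embedded eigenvalues of one-dimensional discrete Schrödinger operators with decaying potentials*, arXiv:2609.03224.
6. H. Davenport and H. Halberstam, *The values of a trigonometrical polynomial at well spaced points*, Mathematika 13 (1966), 91–96.
7. M. S. P. Eastham and H. Kalf, *Schrödinger-type operators with continuous spectra*, Pitman, 1982.
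8. R. Froese, I. Herbst, M. Hoffmann-Ostenhof and T. Hoffmann-Ostenhof, *On the absence of positive eigenvalues for one-body Schrödinger operators*, J. Analyse Math. 41 (1982), 272–284.
9. L. Hörmander, *The Analysis of Linear Partial Differential Operators II*, Springer, 1983.
10. T. Kato, *Growth properties of solutions of the reduced wave equation with a variable coefficient*, Comm. Pure Appl. Math. 12 (1959), 403–425.
11. W. Liu, *Criteria for eigenvalues embedded into the absolutely continuous spectrum of perturbed Stark type operators*, J. Funct. Anal. 276 (2019), 2936–2967.
12. M. Reed and B. Simon, *Methods of Modern Mathematical Physics IV*, Academic Press, 1978.
13. B. Simon, *On positive eigenvalues of one-body Schrödinger operators*, Comm. Pure Appl. Math. 22 (1969), 531–538.
14. B. Simon, *Tosio Kato's work on non-relativistic quantum mechanics*, arXiv:1711.00528.
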